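\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{restated}[1]{\par\medskip\noindent\textbf{Theorem~\ref{#1}.}\itshape}{\par\medskip}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\Greedy}{\textsf{Greedy}}
\newcommand{\mypar}[1]{\medskip\noindent\textbf{#1}}

\title{The Round Complexity of Distributed Submodular Maximization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The best known MapReduce algorithms for maximizing a monotone submodular function under a cardinality or matroid constraint use $O(1/\eps)$ rounds to obtain a $1-1/e-\eps$ approximation. It has been open whether this many rounds are needed, and even whether the number of rounds must grow as $\eps\to0$. We show that the right number is $\Theta(1/\sqrt{\eps})$. Our algorithm handles any matroid, does not duplicate the data, and works with any polynomial amount of space beyond the size of a solution. Our lower bound holds already for a cardinality constraint, against all polynomial-time algorithms in which a machine evaluates the function only on elements that it stores. We also show that the speedup does not extend to all hereditary constraints, where matching the greedy algorithm up to $\eps$ can take $\Omega(1/\eps)$ rounds.
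\end{abstract}

\section{Introduction}

Many tasks in data summarization, clustering and sensor placement ask for a feasible set that maximizes a monotone submodular function. On one machine the problem is well understood. The greedy algorithm achieves a $1-1/e$ approximation for a cardinality constraint~\cite{NWF78}, the continuous greedy algorithm does so for any matroid~\cite{CCPV11}, and polynomially many value queries cannot do better~\cite{NW78}.

When the data is spread over many machines, the main cost is the number of \emph{rounds} of communication. Barbosa, Ene, Nguy\~{\^{e}}n and Ward~\cite{BENW16} showed that both greedy algorithms can be run in $O(1/\eps)$ MapReduce rounds at a loss of $\eps$ in the ratio. Later algorithms for a cardinality constraint use less communication or less total memory, but still take $\Theta(1/\eps)$ rounds~\cite{AK18,LV19}. Liu and Vondr\'ak~\cite{LV19} asked whether $\Theta(1/\eps)$ rounds are necessary, and noted that nothing ruled out a $1-1/e$ approximation in a constant number of rounds.

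\subsection{Our Contributions}

We answer both questions: the round complexity is $\Theta(1/\sqrt\eps)$. Below, $n$ is the size of the ground set, $k$ is the maximum size of a solution, and $S$ is the space on each machine. The model is described in Section~\ref{sec:model}, and Table~\ref{tab:results} lists old and new bounds.

\mypar{A faster parallel continuous greedy algorithm.}
Our main result is a quadratic reduction in the number of rounds.

\begin{restated}{thm:main}
Fix an integer $h\ge2$. Let $f:2^V\to\R_+$ be monotone submodular, let $\I$ be a matroid of rank $k$, and let $\eps\in(0,1)$. There is a randomized $O(1/\sqrt\eps)$-round algorithm that returns a $(1-1/e-\eps)$-approximation to $\max_{A\in\I}f(A)$ with probability at least $1-e^{-k/\eps}$. It runs in polynomial time on $O(\lceil n/S\rceil)$ machines with space $S=O\big(n^{1/h}(k/\eps^{3/2})^{1-1/h}\big)$.
\end{restated}

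For $h=2$ the space is $O(\sqrt{nk}/\eps^{3/4})$. In comparison, \cite{BENW16} uses space $O(\sqrt{nk}/\eps)$ for a cardinality constraint and $O(\sqrt{nk}/\eps^{3/2})$ for a matroid, and either makes $\Theta(1/\eps)$ copies of the data or takes $O(1/\eps^2)$ rounds. For large $h$, our space exceeds $k/\eps^{3/2}$ by only an arbitrarily small power of $n$.

\mypar{A matching lower bound.}
No algorithm in the model is faster, even for a cardinality constraint and even with far more space.

\begin{restated}{thm:lower}
There is a constant $C$ with the following property. Consider a randomized $r$-round algorithm for $\max_{|A|\le k}f(A)$ on $M$ machines with space $S\ge k$. Suppose that either
\begin{enumerate}
\item[(i)] $S\le n/(Cr^7)$, the algorithm makes at most $Q$ queries, and $k\ge Cr^3\log(2rMQ)$; or
\item[(ii)] $S\le\sqrt{nk}/(Cr^3)$ and $k\ge Cr^3\log(2rM)$.
\end{enumerate}
Then for some monotone submodular $f$ its expected approximation ratio is at most $1-\frac1e-\frac1{Cr^2}$.
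\end{restated}

Thus, when $k=n^{\Omega(1)}$ and $S=n^{1-\Omega(1)}$, polynomial-time algorithms need $\Omega(1/\sqrt\eps)$ rounds for all $\eps\ge n^{-c}$, for some constant $c>0$. In particular, the exact ratio $1-1/e$ needs polynomially many rounds. Case (ii) allows unlimited local computation, and it covers the space used by our algorithm for $h\ge3$ when $\eps$ is fixed and $k\le n^{1-\Omega(1)}$.

\mypar{General hereditary constraints.}
The first theorem of~\cite{BENW16} matches the greedy algorithm up to $\eps$ in $O(1/\eps)$ rounds for \emph{every} hereditary constraint. In that generality it cannot be improved. Recall that the greedy algorithm is a $1/2$-approximation for a linear function over a $2$-system~\cite{KH78}.

\begin{restated}{thm:hereditary}
Fix $r\ge1$ and $c>0$, and let $n$ be large. Every randomized $r$-round algorithm with space $n^{1-c}$ and polynomially many machines and queries has expected approximation ratio at most $\frac12-\frac1{20(r+2)}$ for maximizing a non-negative linear function over a $2$-system.
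\end{restated}

Two questions remain open. We do not treat non-monotone functions, and we do not know whether the bound on $Q$ in case (i) can be dropped.

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|}
\hline
Constraint & Approx. & Rounds & Citation\\ \hline
cardinality & $1-1/e-\eps$ & $O(1/\eps)$ & \cite{BENW16,AK18,LV19}\\
matroid & $1-1/e-\eps$ & $O(1/\eps)$ & \cite{BENW16}\\
cardinality, matroid & $1-1/e-\eps$ & $O(1/\sqrt\eps)$ & Theorem~\ref{thm:main}\\
cardinality, matroid & $1-1/e-\eps$ & $\Omega(1/\sqrt\eps)$ & Theorem~\ref{thm:lower}\\ \hline
$2$-system, linear $f$ & $1/2-\eps$ & $O(1/\eps)$ & \cite{BENW16}\\
$2$-system, linear $f$ & $1/2-\eps$ & $\Omega(1/\eps)$ & Theorem~\ref{thm:hereditary}\\ \hline
\end{tabular}
\caption{Rounds for distributed maximization of a monotone submodular function.}
\label{tab:results}
\end{table}

\subsection{Techniques}

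We start from the idea of~\cite{BENW16}. The algorithm works on a random sample together with a pool, and a round of communication adds to the pool the elements that would have changed its choices. An optimal element joins the pool only once, so a typical one of $r$ rounds brings in a $1/r$ fraction of the optimum. Giving up this fraction costs $1/r$.

We instead use the new elements to get ahead. Scale the optimal value to $1$. Suppose that the continuous greedy algorithm falls short of its required rate by $g$, and that the missing optimal elements have value $b$. Exchanging a $\gamma$ fraction of them into the current solution gains about $\gamma g-\gamma^2b$, which is $\Omega(g^2/b)$ for the best $\gamma$. If we communicate only when $g\ge\eps$, then $r$ rounds with $b\approx1/r$ gain about $r^2\eps^2$. After $O(1/\sqrt\eps)$ rounds the gain exceeds $\eps$ and pays for a larger tolerance, so the remaining rounds form a geometric series. The estimate $\gamma g-\gamma^2b$ can fail for the multilinear extension, because removing a small part of a solution may raise marginal values sharply. We therefore average the extension over all scalings of the current solution, which makes the marginal values stable.

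The lower bound uses a cycle of $\Theta(r)$ blocks. Each block hides a few \emph{rare} elements among many common ones, and the rare elements of a block can be recognized only on a machine that holds many rare elements of that block or a neighboring one. An $r$-round algorithm must therefore pass from rare elements to common ones as it goes around the cycle. The objective charges a quadratic penalty for differences between neighbors, and the cheapest transition costs $\Theta(1/r^2)$.

\subsection{Related Work}

Kumar et al.~\cite{KMVV13} introduced the sample-and-prune technique, whose number of rounds depends logarithmically on the input. Two-round algorithms were given in~\cite{MKSK13,BENW15,MZ15}; they reach $0.545$ for a cardinality constraint~\cite{MZ15}. Chen, Dey and Kuhnle~\cite{CDK22} ran low-adaptivity algorithms inside the framework of~\cite{BENW16}. Assadi and Khanna~\cite{AK18} proved a tradeoff between rounds and communication for constant-factor approximation, which does not concern the dependence on $\eps$.

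Our algorithm borrows several tools. The sampling scheme of Section~\ref{sec:greedy} follows~\cite{KMVV13} and Clarkson's reweighting method~\cite{Cla95}. Taking long continuous greedy steps with updated marginal values is due to Badanidiyuru and Vondr\'ak~\cite{BV14}, and averaging over subsampling rates is due to Filmus and Ward~\cite{FW14}. Closest to our analysis is the recent streaming algorithm of Hajiaghayi, Mittal and Monemizadeh~\cite{HMM26}. It uses a potential of the same form as ours, an inverse square root threshold, and a tolerance that grows with the gain so far. In streaming, $\Theta(1/\eps)$ passes are necessary and sufficient~\cite{HMM26}. The quadratic saving here comes from Lemma~\ref{lem:exchange}, whose error term involves only the newly found part of the optimum.

Our first lower bound builds on the symmetry gap method~\cite{Von13} and on the layered instances of Li, Liu and Vondr\'ak~\cite{LLV20} for the adaptive complexity model, where adjacent layers are also tied by a quadratic penalty. That model forbids adaptive queries within a round, whereas a MapReduce machine may make any number of them, so a different instance is needed. The second lower bound uses a hidden large feasible set, as in the hardness result for $p$-systems in~\cite{BV14}.

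\section{The model}
\label{sec:model}

We work in the Massively Parallel Communication model~\cite{BKS13,ANOY14}, as does~\cite{BENW16}. There are $M$ machines with $S$ words each, and a word holds an element or a number. The elements start out partitioned arbitrarily among the machines. In a round, each machine computes locally and then sends and receives $O(S)$ words. The function and the constraint are given by oracles, and \emph{a machine may query only sets of elements that it stores}. Some such rule is needed, since otherwise one machine could go through the names of all elements and run a sequential algorithm.

Our lower bounds hold in a more permissive model in which all information is shared. At the start of a round the algorithm \emph{names} $M$ sets of at most $S$ elements, as an arbitrary function of all earlier answers. It then makes adaptive queries, each contained in one of these sets. After $r$ rounds it outputs any feasible set.

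\section{Preliminaries}

Until Section~\ref{sec:lower}, $f:2^V\to\R_+$ is monotone submodular and $\I$ is a matroid of known rank $k$. We write $f(A\mid B)=f(A\cup B)-f(B)$, and $w(A)=\sum_{v\in A}w(v)$ for weights $w$. We add $k$ \emph{dummy} elements that $f$ ignores, and call a set independent if it has size at most $k$ and its other elements are independent. This is again a matroid, and every independent set extends to a basis using dummies. Let $\opt$ be an optimal basis. The \emph{multilinear extension} $F(x)$ is the expected value of $f$ on a set containing each $v$ independently with probability $x_v$.

Greene's exchange theorem~\cite{Gre73} says that for bases $I,K$ and any $B\subseteq K$, there is $D\subseteq I$ such that $(I\setminus D)\cup B$ and $(K\setminus B)\cup D$ are bases. Counting shows that both unions are disjoint. We use two known consequences; see~\cite{GM75} for the first and~\cite{CVZ10} for the second.

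\begin{lemma}\label{lem:partition}
Let $I$ and $K=B_0\sqcup\dots\sqcup B_m$ be bases. There is a partition $I=D_0\sqcup\dots\sqcup D_m$ such that $(I\setminus D_a)\sqcup B_a$ is a basis for every $a$.
\end{lemma}
\begin{proof}
Obtain $D_0$ from Greene's theorem with $B=B_0$. After contracting $D_0$, the sets $I\setminus D_0$ and $K\setminus B_0$ are bases, and we apply induction to them.
\end{proof}

\begin{lemma}\label{lem:rounding}
Let $\Psi:[0,1]^V\to\R$ be multilinear with non-positive mixed second derivatives, and let $x$ be a given convex combination of $m$ bases. With $O(km)$ evaluations of $\Psi$ we can find a basis $I$ inside their union with $\Psi(\one_I)\ge\Psi(x)$.
\end{lemma}
\begin{proof}
Take two distinct bases $I,I'$ of the combination, and $v\in I\setminus I'$, $v'\in I'\setminus I$ such that $I-v+v'$ and $I'-v'+v$ are bases. Replacing $I$ by the first, or $I'$ by the second, moves $x$ in opposite directions along $\one_{v'}-\one_v$. Since $\Psi$ is convex on this line, the better move does not decrease $\Psi$. After at most $k$ moves the two bases coincide and can be merged.
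\end{proof}

\section{A Parallel Greedy Subroutine}
\label{sec:greedy}

Our algorithm runs on one machine, the \emph{coordinator}, and sees the ground set only through the subroutine of this section. The integer $h\ge2$ is fixed, and hidden constants depend on it.

\mypar{Levels.}
Let $P$ be a parameter. We assume $P\le n$, since otherwise the whole input will fit on one machine, and we set $\rho=(P/n)^{1/h}$. For $i\in[h]$, let $X_i$ contain each element with probability $\rho^{h-i}$, all choices being independent. Thus $X_h=V$. Every element has a \emph{level}, which is initially $1$, or $h$ for a dummy. An element of level $i$ is \emph{available} if it is in $X_i$. The coordinator stores all available elements.

\mypar{Calls and fetches.}
A \emph{call} to \Greedy{} is given non-negative weights that may decrease, but not increase, as elements are picked. It builds a basis $J$ in $k$ \emph{picks}. In a pick, the candidates are all $v\in V\setminus J$ with $J+v\in\I$, in order of decreasing current weight, with ties broken in a fixed way. The first available candidate is added to $J$, and the candidates before it are \emph{skipped}. The \emph{value} of the call is the sum of the weights that the picked elements had when picked. A call needs no communication.

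After one or more calls the coordinator may \emph{fetch}. It broadcasts a description of these calls, every element skipped in any of them moves up one level, and the elements that become available are sent to the coordinator. An available element is never skipped, so it stays available. Moreover,
\begin{equation}\label{eq:levels}
\text{each element moves up in at most $h-1$ fetches.}
\end{equation}

\begin{lemma}\label{lem:greedy}
If no element of $K\in\I$ is skipped in a call, then the total weight of $K$ at the end of the call is at most the value of the call.
\end{lemma}
\begin{proof}
Extend $K$ to a basis with dummies. For $t=k,\dots,1$, the $t$ elements of $K$ not yet labeled contain a candidate for pick $t$, by the augmentation property. Label it $v_t$. It is not skipped, so at pick $t$ it weighs no more than the picked element, and later its weight does not increase.
\end{proof}

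\begin{lemma}\label{lem:space}
Suppose that there are at most $P$ picks in total and that each broadcast has $O(P)$ words. With probability at least $1-2he^{-P/4}$, space $S=O(P/\rho)=O(n^{1/h}P^{1-1/h})$ on $O(\lceil n/S\rceil)$ machines suffices, and each fetch takes $O(1)$ rounds.
\end{lemma}
\begin{proof}
Simulate each pick by scanning the candidates in order, and reveal whether $v\in X_i$ only when $v$ is first scanned at level $i$. For $i<h$, the revealed bits of $X_i$ are independent coins of bias $\rho^{h-i}$, and each pick reveals at most one success. By a Chernoff bound, at most $\lceil2P/\rho^{h-i}\rceil$ of these bits are revealed, except with probability $e^{-P/4}$. This also bounds the number of elements that move to level $i+1$. Each of them lies in $X_{i+1}$ with probability $\rho^{h-i-1}$, independently of everything before its move. So at most $6P/\rho$ of them become available at that level, except with probability $e^{-P}$. Similarly $|X_1|$, whose mean is $n\rho^{h-1}=P/\rho$, is at most $6P/\rho$ except with probability $e^{-P}$.

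There are $O(\rho^{1-h})$ machines, so a broadcast along a tree of degree $\lceil2/\rho\rceil$ takes $O(1)$ rounds. Each machine then determines which of its elements were skipped, and all replies together have size $O(S)$.
\end{proof}

As a first application we obtain a rough estimate of the optimum.

\begin{lemma}\label{lem:rough}
With $h$ calls and $h$ fetches we can find a basis of value at least $f(\opt)/(2h)$.
\end{lemma}
\begin{proof}
Make $h$ calls with weights $f(v\mid J)$, fetching after each, and let $J_1,\dots,J_h$ be the results. By~\eqref{eq:levels}, $\opt=K_1\cup\dots\cup K_h$, where no element of $K_i$ is skipped in call $i$. Lemma~\ref{lem:greedy} gives $f(K_i)\le f(J_i)+\sum_{v\in K_i}f(v\mid J_i)\le2f(J_i)$, and $f$ is subadditive.
\end{proof}

\section{A Faster Parallel Continuous Greedy Algorithm}
\label{sec:alg}

We first suppose that we are given a target $\Lambda>0$, and we replace $f$ by the monotone submodular function $\min\{f/\Lambda,1\}$. The algorithm is defined for every $\Lambda$, but we analyze its solution only for targets that do not exceed the optimum, so that $f(\opt)=1$. The target is removed at the end of the section. We treat all expectations as computed exactly; Appendix~\ref{sec:estimates} replaces them by sampling.

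\mypar{Prefixes.}
A \emph{prefix} $\Pi$ is a list of bases with non-negative coefficients that sum to $1-T$, where $T\in[0,1]$ is its \emph{remaining time}. Let $R_\Pi$ be the random set obtained by including each element of each basis independently, with probability equal to the coefficient of the basis. Let $U(\Pi)=1-\Ex f(R_\Pi)$. We call $\Pi$ \emph{$\sigma$-good} if
\[
e^{-T}U(\Pi)+24\sigma\sqrt T\le 1/e+\eps .
\]
The first term is the deficit that an ideal continuous greedy algorithm would end with, and the second is a reserve. The empty prefix is $(\eps/24)$-good. The algorithm proceeds in \emph{stages}, each of which turns a $\sigma$-good prefix into a $(5\sigma/4)$-good one.

\mypar{The potential.}
Fix $\Pi$ and $\sigma$ with $24\sigma<\sqrt T$. Let $q=\lceil h/\sigma\rceil$ and $\delta=T/q$. A stage works with \emph{copies} $(v,i)\in V\times[q]$, and we refer to $V\times\{i\}$ as \emph{layer} $i$. Sets of copies are identified with their indicator vectors. For $y\in[0,1]^{V\times[q]}$ and $p\in[0,1]$, activate each copy $(v,i)$ independently with probability $p\delta y_{v,i}$. Let $R_p(y)$ consist of $R_\Pi$ and all elements that have an active copy. For $0\le j\le q$, write $s=j\delta$ and define
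\begin{align*}
\Phi_j(y)&=\int_0^1 e^{ps-T}\,\Ex[1-f(R_p(y))]\,dp, &
u_j(y)&=\int_0^1 p\,e^{ps-T}\,\Ex[1-f(R_p(y))]\,dp,\\
\beta_j(A;y)&=\int_0^1 p\,e^{ps-T}\,\Ex[f(A\mid R_p(y))]\,dp, &
w_j(v;y)&=\beta_j(\{v\};y).
\end{align*}
We want to keep the potential $\Phi_j$ small. Initially it equals $\Phi_0(0)=e^{-T}U(\Pi)$.

\mypar{The algorithm for one stage.}
We maintain a set $Z$ of copies, initially empty, whose first $j$ layers are bases $Z_1,\dots,Z_j$ after step $j$. For $j=1,\dots,q$, with $s=j\delta$, step $j$ is as follows.
\begin{enumerate}
\item \emph{Advance.} Call \Greedy{} with weights $w_j(v;Z)$, adding each picked element to layer $j$ of $Z$ at once. Let $\theta$ be the value of the call, and let $g=u_j(Z)-\theta$ for the resulting $Z$.
\item If $g\le\sigma/\sqrt s$, the step ends. Otherwise the step is \emph{stuck}, and we fetch for this call.
\item \emph{Exchange.} Let $\gamma=\sqrt{\sigma/s}$. If $\gamma\le1/5$, make $h-1$ \emph{attempts}, described below. They all start from the same $Z$, and each is followed by a fetch for its calls. Among $Z$ and the outcomes of the attempts, keep the one with the smallest $\Phi_j$.
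\item If at least $25h/\sqrt\sigma$ steps have been stuck, leave the loop.
\end{enumerate}
In an attempt, let $\lambda=(1-\gamma)^{-5}$ and start with an empty set $A$ of copies. For $i=1,\dots,j$, call \Greedy{} with the weights
\[
\lambda\,w_j(v;Z)\ \text{ for } v\in Z_i,\qquad\qquad w_j(v;Z+\gamma A)\ \text{ for } v\notin Z_i,
\]
adding $(v,i)$ to $A$ whenever some $v\notin Z_i$ is picked. The resulting bases form the layers of a set $Z'$. The outcome is obtained by rounding $(1-\gamma)Z+\gamma Z'$ one layer at a time, using Lemma~\ref{lem:rounding} with $\Psi=-\Phi_j$.

When the loop ends after step $j$, we choose $p\in[0,1]$ to minimize
\[
\pi(p)=e^{ps-T}\,\Ex[1-f(R_p(Z))]+30\sigma\sqrt{T-ps},
\]
and we append $Z_1,\dots,Z_j$ to $\Pi$, each with coefficient $p\delta$. The new remaining time is $T-ps$.

\mypar{The analysis.}
The main task is to prove the following.

\begin{theorem}\label{thm:stage}
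A stage makes $O(\sigma^{-1/2})$ fetches and $O(\sigma^{-3/2})$ calls. If $f(\opt)=1$ and $\Pi$ is $\sigma$-good, then the new prefix is $(5\sigma/4)$-good.
\end{theorem}

The resource bounds are immediate, so assume $f(\opt)=1$. We begin with the properties of the potential. Part (d) is the reason for averaging over $p$.

\begin{lemma}\label{lem:potential}
For every $j$ and $y$ the following hold.
\begin{enumerate}
\item[(a)] $\beta_j(A;y)$ is monotone and submodular in $A$, vanishes at $A=\emptyset$, and is non-increasing in $y$. Also $\beta_j(\opt;y)=u_j(y)\le1/2$.
\item[(b)] $\Phi_j$ is multilinear with non-negative mixed second derivatives. The quantity $-\partial\Phi_j/\partial y_{v,i}$ is at most $\delta w_j(v;y)/(1-\delta)$, and it equals $\delta w_j(v;y)$ if $y_{v,i}=0$.
\item[(c)] If $y\le y'$, then $\beta_j(A;y)\le\beta_j(A;y')+\Phi_j(y)-\Phi_j(y')$.
\item[(d)] For $\gamma\in[0,1)$, we have $w_j(v;(1-\gamma)y)\le(1-\gamma)^{-3}w_j(v;y)$.
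\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from the same properties of $f$, from $f(\opt\cup R)=1$ for all $R$, and from $s\le T$.

For (b), let $y^0$ be $y$ with coordinate $(v,i)$ set to zero. Then $-\partial\Phi_j/\partial y_{v,i}=\delta w_j(v;y^0)$, which is non-increasing in the other coordinates. The marginal value of $v$ is zero when $(v,i)$ is active, and this has probability at most $\delta$. Hence $w_j(v;y)\ge(1-\delta)w_j(v;y^0)$.

For (c), monotonicity gives $f(A\mid R)\le f(A\mid R')+f(R')-f(R)$ whenever $R\subseteq R'$. Couple the sets so that $R_p(y)\subseteq R_p(y')$, integrate, and use $p\le1$.

For (d), note that $R_p((1-\gamma)y)$ is distributed as $R_t(y)$ with $t=(1-\gamma)p$, and that $ps\le ts+\gamma$. Substituting $t$ for $p$,
\[
w_j(v;(1-\gamma)y)\le\frac{e^\gamma}{(1-\gamma)^2}\int_0^{1-\gamma}t\,e^{ts-T}\,\Ex[f(v\mid R_t(y))]\,dt\le\frac{w_j(v;y)}{(1-\gamma)^3}.\qedhere
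\]
\end{proof}

\begin{lemma}\label{lem:advance}
If the advance in step $j$ turns $Z^-$ into $Z$, then $\Phi_j(Z)\le\Phi_{j-1}(Z^-)+\delta\max\{g,0\}+\delta^2/2$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:potential}(b), $\Phi_j(Z)=\Phi_j(Z^-)-\delta\theta$. Using $1-e^{-p\delta}\le p\delta$ and then part (c) with $A=\opt$,
\[
\Phi_j(Z^-)-\Phi_{j-1}(Z^-)\le\delta u_j(Z^-)\le\delta\big(u_j(Z)+\delta\theta\big).
\]
So the increase is at most $\delta(g+\delta\theta)=\delta\big((1-\delta)g+\delta u_j(Z)\big)$, and $u_j(Z)\le1/2$.
\end{proof}

For a stuck step $j$, let $Z$ be the set after the advance, let $B$ be the set of elements of $\opt$ that the advance skipped, and let
\[
b=\beta_j(\opt;Z)-\beta_j(\opt\setminus B;Z).
\]
These quantities have a bounded sum. Indeed, order $\opt$ arbitrarily and let $c_v$ be the marginal value of $v$ with respect to its predecessors. Submodularity gives $b\le\frac12f(B\mid\opt\setminus B)\le\frac12\sum_{v\in B}c_v$. Since $\sum_vc_v\le1$, it follows from~\eqref{eq:levels} that
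\begin{equation}\label{eq:sumb}
\sum_{\text{stuck steps}}b\le h/2 .
\end{equation}
The next lemma is the heart of the proof. Its second-order term is proportional to $b$, rather than to the whole optimum.

\begin{lemma}\label{lem:exchange}
In a stuck step, $g\le b$. If $\gamma\le1/5$, the exchange decreases $\Phi_j$ by at least $\gamma s(g-5\gamma b)/h$.
\end{lemma}
\begin{proof}
Write $\beta$ and $w$ for $\beta_j(\cdot\,;Z)$ and $w_j(\cdot\,;Z)$, and let $B_0=\opt\setminus B$. Each element of $B$ has moved up once, so by~\eqref{eq:levels} it cannot be skipped in all $h-1$ attempts. Hence we can write $B=B_1\sqcup\dots\sqcup B_{h-1}$, where no element of $B_a$ is skipped in attempt $a$. If no attempts are made, take any partition.

By Lemma~\ref{lem:partition}, each layer has a partition $Z_i=D_{i,0}\sqcup\dots\sqcup D_{i,h-1}$ such that every $(Z_i\setminus D_{i,a})\sqcup B_a$ is a basis. Let $d_a=\frac1j\sum_{i\le j}w(D_{i,a})$. The elements of $Z$ were available during the advance, so it skipped no element of $(Z_i\setminus D_{i,0})\sqcup B_0$. By Lemma~\ref{lem:greedy}, this basis has $w$-weight at most $\theta$. Averaging over $i$,
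\begin{equation}\label{eq:cheap}
\sum_{a\ge1}d_a\le\theta-w(B_0)\le\theta-\beta(B_0)=b-g .
\end{equation}
In particular $g\le b$.

Now consider attempt $a$, and let $A$ be its final set of added copies. Let $Y_i=Z_i\setminus Z_i'$, and let $Y=Z\setminus Z'$ be the corresponding set of copies. Put
\[
\phi=\Phi_j(Z)-\Phi_j(Z+\gamma A)\ge0,\qquad\tau=\gamma\delta\sum_{i\le j}w(Y_i).
\]
By Lemma~\ref{lem:potential}(b), the weights of the copies in $A$, taken when they were picked, sum to $\phi/(\gamma\delta)$. Apply Lemma~\ref{lem:greedy} to the call for layer $i$ and the basis $(Z_i\setminus D_{i,a})\sqcup B_a$, and sum over $i$. This gives
\[
\frac{\phi}{\gamma\delta}+\lambda\sum_{i\le j}w(Z_i\setminus Y_i)\ \ge\ \lambda\sum_{i\le j}w(Z_i\setminus D_{i,a})+j\sum_{v\in B_a}w_j(v;Z+\gamma A).
\]
By Lemma~\ref{lem:potential}(a) and (c), the last sum is at least $\beta(B_a)-\phi$. Multiplying by $\gamma\delta$ and using $j\delta=s\le1$, we obtain
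\begin{equation}\label{eq:add}
(1+\gamma)\phi-\lambda\tau\ \ge\ \gamma s\big(\beta(B_a)-\lambda d_a\big).
\end{equation}

The point that is rounded is $(1-\gamma)Z+\gamma Z'=Z+\gamma A-\gamma Y$. Every point on the segment from $Z+\gamma A$ to it is at least $(1-\gamma)Z$. Since $\delta\le\sigma\le\gamma$, Lemma~\ref{lem:potential}(a), (b) and (d) show that $-\partial\Phi_j/\partial y_{v,i}\le\delta(1-\gamma)^{-4}w(v)$ on this segment. So removing $\gamma Y$ increases $\Phi_j$ by at most $(1-\gamma)^{-4}\tau=(1-\gamma)\lambda\tau$. Rounding does not increase $\Phi_j$. Therefore attempt $a$ decreases $\Phi_j$ by at least
\[
\phi-(1-\gamma)\lambda\tau\ \ge\ (1-\gamma)\big((1+\gamma)\phi-\lambda\tau\big)\ \ge\ (1-\gamma)\gamma s\big(\beta(B_a)-\lambda d_a\big),
\]
where we used~\eqref{eq:add}. Submodularity gives $\sum_{a\ge1}\beta(B_a)\ge\beta(B)\ge b$. Together with~\eqref{eq:cheap}, this shows that the decreases of all attempts sum to at least
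\[
(1-\gamma)\gamma s\big(b-\lambda(b-g)\big)=(1-\gamma)\lambda\cdot\gamma s\big(g-(1-1/\lambda)b\big).
\]
We have $(1-\gamma)\lambda\ge1$ and $1-1/\lambda\le5\gamma$. So if $g>5\gamma b$, the best attempt achieves the stated decrease. Otherwise there is nothing to prove, because the exchange never increases $\Phi_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stage}]
A step that is not stuck has $g\le\sigma/\sqrt{j\delta}$, and a stuck step has $g\le b$. By Lemma~\ref{lem:advance} and~\eqref{eq:sumb}, all advances together increase the potential by at most
\begin{equation}\label{eq:loss}
\sum_{j=1}^q\frac{\delta\sigma}{\sqrt{j\delta}}+\frac{\delta h}2+\frac{q\delta^2}2\ \le\ 2\sigma\sqrt T+h\delta\ \le\ 3\sigma\sqrt T .
\end{equation}
Let $j$ be the last step and $Z$ the final set. We claim that
\begin{equation}\label{eq:close}
\int_0^1\pi(p)\,dp=\Phi_j(Z)+30\sigma\int_0^1\sqrt{T-ps}\,dp\ \le\ e^{-T}U(\Pi)+23\sigma\sqrt T .
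\end{equation}
If $j=q$, then $s=T$ and the second term equals $20\sigma\sqrt T$, so the claim follows from~\eqref{eq:loss}.

Otherwise at least $25h/\sqrt\sigma$ steps were stuck. By~\eqref{eq:sumb}, at least $20h/\sqrt\sigma$ of them have $b\le\sqrt\sigma/10$. In such a step, $\gamma\sqrt\sigma=\sigma/\sqrt s<g\le b\le\sqrt\sigma/10$. Hence $\gamma<1/10$ and $5\gamma b\le\gamma\sqrt\sigma/2$, and by Lemma~\ref{lem:exchange} the exchange decreases the potential by at least
\[
\frac{\gamma s}{h}\cdot\frac{\gamma\sqrt\sigma}{2}=\frac{\sigma^{3/2}}{2h}.
\]
The total decrease is at least $10\sigma\ge10\sigma\sqrt T$. The second term in~\eqref{eq:close} is at most $30\sigma\sqrt T$, and the claim follows because $3-10+30=23$.

For the new prefix $\Pi'$ and its remaining time $T'$, we have $e^{-T'}U(\Pi')+24\cdot\frac54\sigma\sqrt{T'}=\min_p\pi(p)$. By~\eqref{eq:close} this is at most $1/e+\eps-\sigma\sqrt T$.
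\end{proof}

It remains to chain the stages together and to find the target.

\begin{lemma}\label{lem:target}
Given $\Lambda$ and $\eps$, we can compute a basis with $O(\eps^{-1/2})$ fetches and $O(\eps^{-3/2})$ calls. If $\Lambda$ is at most the optimum, its value under the original function is at least $(1-1/e-\eps)\Lambda$.
\end{lemma}
\begin{proof}
Start with the empty prefix and $\sigma=\eps/24$. While $24\sigma<\sqrt T$, run a stage and multiply $\sigma$ by $5/4$. The loop ends at the latest when $\sigma\ge1/24$. The numbers of fetches and calls are geometric sums, and the final prefix has $O(1/\eps)$ bases. At the end $T\le24\sigma\sqrt T$, so Theorem~\ref{thm:stage} gives
\[
U(\Pi)\le e^{-T}U(\Pi)+T\le1/e+\eps .
\]
Let $x$ be the convex combination of the bases of $\Pi$, with coefficient $T$ on the dummy basis. By the union bound $\Pr[v\in R_\Pi]\le x_v$, so $F(x)\ge1-U(\Pi)$. Round $x$ using Lemma~\ref{lem:rounding}.
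\end{proof}

\begin{theorem}\label{thm:main}
Fix an integer $h\ge2$. Let $f:2^V\to\R_+$ be monotone submodular, let $\I$ be a matroid of rank $k$, and let $\eps\in(0,1)$. There is a randomized $O(1/\sqrt\eps)$-round algorithm that returns a $(1-1/e-\eps)$-approximation to $\max_{A\in\I}f(A)$ with probability at least $1-e^{-k/\eps}$. It runs in polynomial time on $O(\lceil n/S\rceil)$ machines with space $S=O\big(n^{1/h}(k/\eps^{3/2})^{1-1/h}\big)$.
\end{theorem}
\begin{proof}
Let $\alpha=1-1/e$, and let $\Lambda_0$ be the value found by Lemma~\ref{lem:rough}. If $\Lambda_0=0$ we are done. We maintain $\Lambda^-\le\Lambda^+$ such that we have a basis of value at least $\alpha\Lambda^-$ and $f(\opt)\le\Lambda^+$. Initially $\Lambda^-=\Lambda_0$ and $\Lambda^+=2h\Lambda_0$.

While $\Delta=\Lambda^+-\Lambda^-$ exceeds $\eps\Lambda_0$, apply Lemma~\ref{lem:target} with target $\Lambda=\Lambda^-+\Delta/2$ and accuracy $\eps'=\Delta/(16h\Lambda_0)$. Note that $\eps'\Lambda\le\Delta/8\le\alpha\Delta/4$. If the result has value at least $(\alpha-\eps')\Lambda$, we may therefore raise $\Lambda^-$ by $\Delta/4$. If not, then $f(\opt)<\Lambda$, and we lower $\Lambda^+$ by $\Delta/4$. At the end we have a basis of value at least $\alpha(f(\opt)-\eps\Lambda_0)\ge(\alpha-\eps)f(\opt)$.

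The accuracies $\eps'$ decrease geometrically and are all at least $\eps/(16h)$. Hence there are $O(\eps^{-1/2})$ fetches and $O(k\eps^{-3/2})$ picks in total. A broadcast consists of the prefix, the set $Z$, and the picks of one advance or one attempt with their weights, which is $O(k/\eps)$ words. Apply Lemma~\ref{lem:space} with $P$ a large constant multiple of $k\eps^{-3/2}$. The running time is accounted for in Appendix~\ref{sec:estimates}.
\end{proof}

\section{A Matching Lower Bound}
\label{sec:lower}

\begin{theorem}\label{thm:lower}
There is a constant $C$ with the following property. Consider a randomized $r$-round algorithm for $\max_{|A|\le k}f(A)$ on $M$ machines with space $S\ge k$. Suppose that either
\begin{enumerate}
\item[(i)] $S\le n/(Cr^7)$, the algorithm makes at most $Q$ queries, and $k\ge Cr^3\log(2rMQ)$; or
\item[(ii)] $S\le\sqrt{nk}/(Cr^3)$ and $k\ge Cr^3\log(2rM)$.
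\end{enumerate}
Then for some monotone submodular $f$ its expected approximation ratio is at most $1-\frac1e-\frac1{Cr^2}$.
\end{theorem}

\mypar{The instance.}
Let $\ell=2r+3$, $\eta=1/(400\ell^2)$ and $\kappa=k/\ell$. Let $\nu=\lceil2\kappa/\eta^2\rceil$ in case (i), and $\nu=\lceil2S/\eta\rceil$ in case (ii). For large $C$, both cases give
\begin{equation}\label{eq:params}
\kappa\ge1/\eta\qquad\text{and}\qquad S\nu\le\eta\kappa n/(4\ell).
\end{equation}
Partition $V$ into fixed blocks $V_j$, indexed by the cycle $\mathbb Z_\ell$, with $|V_0|=\nu$ and $|V_j|\ge n/(2\ell)\ge\nu$ for $j\ne0$. Independently for each $j$, choose a uniformly random set $L_j\subseteq V_j$ of $\nu$ \emph{rare} elements, and a uniformly random set $O_j\subseteq L_j$ of size $\lfloor\kappa\rfloor$. Note that $L_0=V_0$. For a set $A$, write
\[
z_j=\frac{|A\cap V_j|}\kappa,\qquad x_j=\frac{|A\cap L_j|}\kappa,\qquad o_j=\frac{|A\cap O_j|}\kappa,\qquad y_j=z_j-x_j .
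\]
For $x\ge o$ and $o\in[0,1]$, define $\chi(x)=\max\{e^{-x/2}-e^{-\eta/2},0\}$ and
\[
\psi(x,o)=\begin{cases}\frac12\big(e^{-x}-\chi(x)^2\big)&\text{if }o\le\eta,\\[2pt] \frac12e^{-(x-o)-\eta}\,(1+\eta-o)&\text{if }o\ge\eta,\end{cases}
\qquad\qquad\bar\psi=\max\{\psi,\eta\}.
\]
The objective is $f(A)=1-\frac1\ell\sum_jG_j(A)$, where
\[
G_j(A)=e^{-(y_j+y_{j+1})/2}\Big(\chi(x_j)\chi(x_{j+1})+\bar\psi(x_j,o_j)+\bar\psi(x_{j+1},o_{j+1})\Big).
\]

\mypar{The analysis.}
We use the following identity, valid for $o,o'\le\eta$:
\begin{equation}\label{eq:identity}
\chi(x)\chi(x')+\psi(x,o)+\psi(x',o')=\tfrac12\big(e^{-x}+e^{-x'}\big)-\tfrac12\big(\chi(x)-\chi(x')\big)^2 .
\end{equation}
If $x,x'\le\eta$, the right side equals $e^{-(x+x')/2}$, and both values of $\psi$ are at least $e^{-\eta}/2>\eta$. Hence
\begin{equation}\label{eq:flat}
G_j(A)=e^{-(z_j+z_{j+1})/2}\qquad\text{whenever }x_j,x_{j+1}\le\eta .
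\end{equation}

\begin{lemma}\label{lem:valid}
The function $f$ is non-negative, monotone and submodular, and $f(\bigcup_jO_j)=1-2\eta$.
\end{lemma}
\begin{proof}
Consider the class of non-negative, non-increasing set functions $G$ for which the drop $\partial_vG(A)=G(A)-G(A+v)$ is non-increasing in $A\not\ni v$. This class is closed under sums. It is closed under products, since $\partial_v(GH)(A)=G(A+v)\,\partial_vH(A)+H(A)\,\partial_vG(A)$. It is closed under $G\mapsto\max\{G,\eta\}$, since the new drop is $\min\{\partial_vG,\max\{G-\eta,0\}\}$.

The class contains $e^{-y_j/2}$ and $\chi(x_j)$, which are convex non-increasing functions of a count. To see that it contains $\psi(x_j,o_j)$, view $\psi\ge0$ as a function of $t=x-o$ and $o$. It is continuous, and
\[
\Big(-2\frac{\partial\psi}{\partial t},\,-2\frac{\partial\psi}{\partial o}\Big)=
\begin{cases}
\big(e^{-(x+\eta)/2},\ e^{-(x+\eta)/2}\big)&\text{if }x\le\eta,\\
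\big(e^{-x},\ e^{-x}\big)&\text{if }o\le\eta\le x,\\
\big(e^{-t-\eta}(1+\eta-o),\ e^{-t-\eta}\big)&\text{if }o\ge\eta .
\end{cases}
\]
Both components are positive, continuous, and non-increasing in $t$ and in $o$. So each $G_j$ is in the class, and $f$ is monotone submodular. By~\eqref{eq:flat}, $f(\emptyset)=0$.

For $A=\bigcup_jO_j$ we have $y_j=0$ and $x_j=o_j\ge1-\eta$. Thus $\chi(x_j)=0$, $\bar\psi(x_j,o_j)=\eta$ and $G_j=2\eta$.
\end{proof}

Let $f^\circ$ be $f$ with every $o_j$ replaced by $0$. Call $A$ \emph{blind} if, for every $j$, either $o_j\le\eta$ or $x_j\ge1/\eta$. Since $\psi(x,o)\le e^{-x}/2$ everywhere, the second alternative forces $\bar\psi=\eta$ regardless of $o_j$. Hence $f(A)=f^\circ(A)$ for blind $A$.

\begin{lemma}\label{lem:gap}
If $|A|\le k$ and $x_j\le\eta$ for some $j$, then $f^\circ(A)\le1-1/e-10\eta$.
\end{lemma}
\begin{proof}
Let $t_j=x_j+(y_j+y_{j+1})/2$ and $t_j'=x_{j+1}+(y_j+y_{j+1})/2$. Since $t_j+t_j'=z_j+z_{j+1}$, these $2\ell$ numbers have average at most $1$. By~\eqref{eq:identity} and $0\le\chi\le\eta/2$,
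\[
1-f^\circ(A)\ge\frac1{2\ell}\sum_j\big(e^{-t_j}+e^{-t_j'}\big)-\frac{\eta^2}8 .
\]
Let $E=\sum_j(|t_j-1|+|t_j'-1|)$. As $\ell$ is odd, $z_0-1=\sum_{j=0}^{\ell-1}(-1)^j\big(\frac{t_j+t_j'}2-1\big)$, and so $x_0=z_0\ge1-E/2$. Going around the cycle,
\[
2(x_0-\eta)\le\sum_j|x_j-x_{j+1}|=\sum_j|t_j-t_j'|\le E .
\]
Together these give $E\ge1-\eta$.

Write $e^{-t}=e^{-1}\big(2-t+\zeta(t-1)\big)$, where $\zeta(t)=e^{-t}-1+t$. We have $\zeta(t)\ge\zeta(|t|)$, the function $\zeta$ is convex and increasing on $[0,\infty)$, and $\zeta(t)\ge t^2/3$ on $[0,1]$. By Jensen's inequality,
\[
1-f^\circ(A)\ge\frac1e\Big(1+\zeta\Big(\frac{1-\eta}{2\ell}\Big)\Big)-\frac{\eta^2}8\ge\frac1e+\frac{(1-\eta)^2}{12e\,\ell^2}-\frac{\eta^2}8\ge\frac1e+\frac1{40\ell^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By averaging, it suffices to consider a deterministic algorithm on the random instance. We may assume that it respects its resource limits whatever answers it receives. Let $\|j\|$ be the distance from $j$ to $0$ on the cycle. For $t\ge1$, obtain $f_t$ from $f^\circ$ by replacing $G_j$ with $e^{-(z_j+z_{j+1})/2}$ whenever $\|j\|,\|j+1\|\ge t$. Then $f_t$ is determined by the sets $L_j$ with $\|j\|\le t$. By~\eqref{eq:flat}, $f_t(A)=f(A)$ if $A$ is blind and $x_j\le\eta$ for all $j$ with $\|j\|\ge t$.

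Consider an imaginary run in which the queries of round $t$ are answered by $f_t$. Regard the output as a set that is named and queried in round $r+1$. We use the Chernoff bound in the following form: a hypergeometric variable with mean at most $\eta\kappa/2$ exceeds $\eta\kappa$ with probability at most $e^{-\eta\kappa/6}$.

A set $W$ named in round $t$ is independent of $L_j$ for $\|j\|\ge t$. For such $j$, the mean of $|W\cap L_j|$ is at most $2\ell S\nu/n\le\eta\kappa/2$, by~\eqref{eq:params}. Next, condition on all the sets $L_j$. This fixes the whole imaginary run, and the sets $O_j$ remain uniformly random. In case (i), for each query $A$ with $x_j<1/\eta$, the mean of $|A\cap O_j|$ is at most $\kappa^2/(\eta\nu)\le\eta\kappa/2$. In case (ii), for each named set $W$, the mean of $|W\cap O_j|$ is at most $S\kappa/\nu\le\eta\kappa/2$.

We have $\eta\kappa=\Omega(k/r^3)$. So for large $C$, a union bound shows that, with probability at least $1-\eta$, none of these intersections exceeds $\eta\kappa$. In this event every query of round $t$ is blind and has $x_j\le\eta$ for all $\|j\|\ge t$. All answers then agree with $f$, and the imaginary run is the real one. The output is blind and has $x_{r+1}\le\eta$, because $\|r+1\|=r+1$, so Lemma~\ref{lem:gap} applies to it. Since $f\le1$, the expected value of the output is at most
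\[
1-1/e-9\eta\le(1-1/e-7\eta)(1-2\eta).
\]
By Lemma~\ref{lem:valid} the optimum is at least $1-2\eta$, and the theorem follows.
\end{proof}

\section{General Hereditary Constraints}
\label{sec:hereditary}

A hereditary family is a \emph{$2$-system} if, for every $W\subseteq V$, the sizes of the maximal feasible subsets of $W$ are within a factor $2$ of each other. Such a constraint can impose a sharp boundary between rare and common elements, which rules out the gradual transition of the previous section.

\begin{theorem}\label{thm:hereditary}
Fix $r\ge1$ and $c>0$, and let $n$ be large. Every randomized $r$-round algorithm with space $n^{1-c}$ and polynomially many machines and queries has expected approximation ratio at most $\frac12-\frac1{20(r+2)}$ for maximizing a non-negative linear function over a $2$-system.
\end{theorem}

\mypar{The instance.}
We may assume $c<1$. Let $S=n^{1-c}$, $\ell=r+2$, $\Gamma=32\ell$ and $\mu=2-8/\Gamma$. Let $\kappa=\Theta(\log^2n)$ be a multiple of $\Gamma$, and let $\kappa_j=\kappa\Gamma^j$. Partition $V$ into fixed blocks $V_0,\dots,V_{r+1}$ with $|V_0|=4\kappa_0$ and $|V_j|\ge32S$ for $j\ge1$. Choose $O_j\subseteq L_j\subseteq V_j$ at random as before, with $|L_j|=4\kappa_j$ and $|O_j|=\mu\kappa_j$. Define $z_j,x_j,y_j$ as before, with $\kappa_j$ in place of $\kappa$. The objective is $f(A)=\sum_jz_j$, and $A$ is feasible if
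\begin{enumerate}
\item[(a)] for every $j$, either $z_j\le1$ or $A\cap V_j\subseteq O_j$; and
\item[(b)] for every $j\ge1$, either $x_{j-1}\le1/4$ or $y_j\le1/2$.
\end{enumerate}
This family is hereditary, its sets have size $O(\log^2n)$, and the optimum $\bigcup_jO_j$ has value $\mu\ell$.

\begin{lemma}
The feasible sets form a $2$-system.
\end{lemma}
\begin{proof}
Let $A$ be a maximal feasible subset of $W$, with counts $z_j,x_j,y_j$. Let $A^*\subseteq W$ be feasible, with counts $z_j^*\le\mu$. Let $i$ be the largest index with $y_i>1/2$, or $0$ if there is none.

Fix $j\ge i$. If $z_j\ge1$ or $W\cap V_j\subseteq A$, then $z_j^*\le\mu z_j$. Otherwise some element of $W\cap V_j$ cannot be added to $A$. The obstacle is neither (a) nor condition (b) for $j+1$, so it is (b) for $j$. Hence $y_j=1/2$ and $W\cap L_j\subseteq A$. By (a), either $z_j^*\le1\le2z_j$, or $A^*\cap V_j\subseteq W\cap O_j\subseteq A$. Thus $z_j^*\le2z_j$ for all $j\ge i$, which settles the case $i=0$.

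If $i\ge1$, then $y_i>1/2$ excludes the last situation for $j=i$, so $z_i^*\le\mu z_i\le2z_i-4/\Gamma$. The blocks before $i$ contain at most $2\sum_{j<i}\kappa_j\le4\kappa_i/\Gamma$ elements of $A^*$. Hence $|A^*|\le2|A|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hereditary}]
As before, take a deterministic algorithm and regard its output as named and queried in round $r+1$. In an imaginary run, declare a query of round $t$ feasible if $z_j\le1$ for all $j$ and (b) holds for all $j\le t$. These answers depend only on $L_0,\dots,L_t$.

A set named in round $t$ is thus independent of $L_j$ for $j\ge t$. Its intersection with $L_j$ has mean at most $\kappa_j/8$, so it has $x_j\le1/4$ except with probability $e^{-\kappa/24}$. Given all the sets $L_j$, a query $A$ with $z_j>1$ has $A\cap V_j\subseteq O_j$ with probability at most $2^{-\kappa}$. So with probability $1-o(1)$ the imaginary run is the real one, and the output has $x_{r+1}\le1/4$ and $z_j\le1$ for all $j$.

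Let $j$ be the first index with $x_j\le1/4$. Then $y_j\le1/2$, by (b) if $j\ge1$ and by $L_0=V_0$ if $j=0$. Hence $z_j\le3/4$, and the ratio is at most
\[
\frac{\ell-1/4}{\mu\ell}=\frac12\cdot\frac{1-1/(4\ell)}{1-1/(8\ell)}\le\frac12-\frac1{16\ell}.
\]
The exceptional event adds only $o(1)$ to the expected ratio.
\end{proof}

\appendix

\section{Analysis with Sampled Estimates}
\label{sec:estimates}

Here we remove the assumption of exact expectations from Section~\ref{sec:alg}. After the truncation of $f$, each of $w_j$, $u_j$, $\Phi_j$, $F$ and the first term of $\pi$ is the mean of a $[0,1]$-valued random variable. One sample of it takes at most two value queries on elements stored by the machine that needs it. Let $\xi=c\eps^4/k$ for a small constant $c$ depending on $h$. We estimate every such quantity from fresh samples, and we minimize $\pi$ over a grid of mesh $\xi$ that contains $1$. By Hoeffding's inequality, polynomially many samples make all estimates accurate to within $\xi$, except with probability $\frac12e^{-k/\eps}$. The algorithm then runs in polynomial time.

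\mypar{Space.}
Each pair of an element and a pick has its own estimated weight. The coordinator computes it if the element is available. Otherwise the element's machine computes it, if and when there is a fetch. These estimates have the same joint distribution as if all were drawn at the time of the pick, so Lemma~\ref{lem:space} is unchanged.

\mypar{Approximation.}
Let $\theta$ and $g$ continue to denote the true values for the elements actually picked. Then Lemmas~\ref{lem:potential} and~\ref{lem:advance} and inequality~\eqref{eq:sumb} hold as stated. The remaining steps change as follows.
\begin{enumerate}
\item Lemma~\ref{lem:greedy} has an additive error $O(k\xi)$, since the weights are scaled by at most $\lambda<4$. Lemma~\ref{lem:rounding} loses $O(\xi)$ per move.
\item The test for being stuck compares $g$ with $\sigma/\sqrt s$ up to an error $O(k\xi)$.
\item Inequality~\eqref{eq:cheap}, and hence $g\le b$, holds up to $O(k\xi)$. An exchange decreases $\Phi_j$ by at least $\max\{\gamma s(g-5\gamma b)/h,0\}-O(kq\xi)$, which includes the rounding and the choice of the best outcome.
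\item A stuck step with $b\le\sqrt\sigma/10$ has $\gamma\le1/10+O(k\xi/\sqrt\sigma)\le1/5$, so its exchange is still carried out.
\item Rounding $p$ up to the grid increases $\pi(p)$ by at most $\xi$, since only the factor $e^{ps-T}\le1$ can grow. So the chosen $p$ is within $O(\xi)$ of the minimum.
\end{enumerate}
A stage has at most $q$ steps, so its total additional error is $O(kq^2\xi)$. We have $q=O(1/\sigma)$, and $\sigma=\Omega(\eps)$ in every stage of every run. For small $c$ the error is therefore at most $\sigma^2$, which is less than $\sigma\sqrt T$. The proof of Theorem~\ref{thm:stage} left exactly $\sigma\sqrt T$ to spare, so that theorem still holds.

Finally, the rounding in Lemma~\ref{lem:target} loses $O(k\xi/\eps)$. For small $c$ this is less than half of the accuracy requested in any run, and it is absorbed by running the stages with half that accuracy. This completes the proof of Theorem~\ref{thm:main}.

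\end{document}
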